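\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=28mm]{geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\one}{{\bf 1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Convex hypersurfaces with only four brake orbits\\ in arbitrarily high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The convex version of Seifert's conjecture predicts at least $n$ brake orbits on a compact convex hypersurface in $\R^{2n}$ which is invariant under a linear anti-symplectic involution. We show that it is false in the class $C^{1,1}$. For every $n\ge4$ we construct a uniformly convex $C^{1,1}$ hypersurface with exactly four brake orbits, which is $C^2$ outside one of them. The examples show that the pinching constant $\sqrt2$ of Szulkin's theorem is optimal in this class. We also give polynomial perturbations of a harmonic oscillator with only three brake orbits below any prescribed period. The conjecture for hypersurfaces which are $C^2$ everywhere remains open.
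\end{abstract}

\section{Introduction and main results}\label{sec:intro}

Jin and Lu \cite[Theorem~1.3]{JL} proved that the symmetric Hofer--Zehnder capacity of an invariant convex domain is the least action of a brake orbit on its boundary. If the boundary is of class $C^{1,1}$, the characteristic flow is well defined and this orbit is an ordinary periodic orbit. The main question about brake orbits, which goes back to Seifert \cite{Se}, is how many more there must be. The expected answer in $\R^{2n}$ is $n$ in all. In this paper we show that, for $C^{1,1}$ boundaries, there is no lower bound which grows with the dimension.

\vspace*{4pt}\noindent{\bf Notation.}
We identify $(\R^{2n},\omega_0)$ with $\C^n$, so that $\omega_0=d\lambda_0$ with $\lambda_0=\frac12\sum(x_jdy_j-y_jdx_j)$, and $X_H=i\nabla H$. Complex conjugation is denoted by $\tau_0$, and $L_0=\R^n$ is its fixed point set. Every linear anti-symplectic involution is linearly symplectically conjugate to $\tau_0$, so we only consider $\tau_0$. The word homogeneous means positively homogeneous. The letters $c,C,N$ denote positive constants which may change from line to line and may depend on the order of the derivative being estimated.

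\subsection{Seifert's conjecture for convex hypersurfaces}

Let $\mathscr D_n$ be the class of domains $D=\{H<1\}\subset\C^n$, where $H$ is $\tau_0$-invariant and homogeneous of degree two, $\nabla H$ is Lipschitz, and $H-c|\cdot|^2$ is convex for some $c>0$. Such a domain is uniformly convex and has $C^{1,1}$ boundary. A {\bf brake orbit} on $\partial D$ is a periodic orbit $x$ of $X_H$ on $\partial D$ with $x(-t)=\tau_0x(t)$. Orbits with the same image are identified. By uniqueness of solutions, the brake orbits are exactly the periodic orbits which meet $L_0$. Each of them meets $L_0$ in two points, half a period apart.

Seifert \cite{Se} suggested that a natural Hamiltonian system has at least $n$ brake orbits in a potential well homeomorphic to the $n$-ball. The same bound is conjectured for smooth star-shaped, and in particular convex, $\tau_0$-invariant hypersurfaces; see \cite{KKK} and \cite[\S1.1]{LX}. An irrational ellipsoid has exactly $n$. Rabinowitz \cite{Ra} proved that one brake orbit exists, and Szulkin \cite{Sz} found $n$ under a pinching condition. For $C^2$ convex hypersurfaces which are also centrally symmetric, Long, Zhang and Zhu \cite{LZZ} found two, and Liu and Zhang \cite{LZ} found $n$. Results under nondegeneracy assumptions are discussed in \cite{KKK,LX}. For closed characteristics without the brake condition, the bound $n$ on smooth convex hypersurfaces is a theorem of \c{C}ineli, Ginzburg and G\"urel \cite{CGG}.

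For $n\ge4$ write $\C^n=\C^3\times\C^{n-3}\ni(w,z)$ and put
\begin{equation}\label{e:H0}
H_0(w,z)=\tfrac12|w|^2+\tfrac14|z|^2 .
\end{equation}
Let $E_1,E_2,E_3$ be the first three complex coordinate axes, let $\one=(1,1,1)$, and let $E_0=\C\cdot(\one,0)$. Our main result is the following.

\begin{theorem}\label{th:main}
Let $n\ge4$. There is a $\tau_0$-invariant function $h:\C^n\to\R$, homogeneous of degree two, with Lipschitz gradient and of class $C^2$ on $\C^n\setminus E_0$, which has the following property. For all sufficiently small $\varepsilon>0$ outside a countable set, the domain
$$
D_\varepsilon=\{H_0+\varepsilon h<1\}
$$
belongs to $\mathscr D_n$, and its boundary carries exactly four brake orbits, namely the circles $\partial D_\varepsilon\cap E_j$, $j=0,1,2,3$.
\end{theorem}

Thus the bound $n$ fails in $\mathscr D_n$ for every $n\ge5$. We do not know of an earlier convex or star-shaped example, of any regularity, with fewer than $n$ brake orbits.

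\begin{remark}
{\rm The conjecture is usually stated for $C^2$ or smooth hypersurfaces, and Theorem~\ref{th:main} does not settle that case. The second fundamental form of $\partial D_\varepsilon$ is bounded and uniformly positive, but we obtain its continuity only outside the single orbit $\partial D_\varepsilon\cap E_0$.}
\end{remark}

The construction uses the resonance $2:1$ in (\ref{e:H0}). The orbits of $H_0$ in $\{w=0\}$ start on a sphere $S^{n-4}\subset L_0$, on which the shift by half a period acts freely. In Lusternik--Schnirelmann theory this sphere accounts for $n-3$ brake orbits. However, it bounds an invariant disc whose centre lies on an orbit of half the period. We first make the whole disc consist of periodic points, by slowing an irrational torus flow to a stop. We then collapse the disc to its centre by a symplectic map. The work lies in doing this with bounded second derivatives and without creating other brake orbits of any period.

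Both steps have predecessors. Torus flows slowed to a stop are the Stepanoff flows \cite{Ox}. Collapsing an invariant set in order to merge fixed points is the idea behind the $C^0$ counterexample to the Arnold conjecture of Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}; for recent smooth constructions with few fixed points see \cite{Ji,Pre}. Our collapsing map comes from the standard description of the complement of the skeleton of a Liouville field \cite{CE}.

\subsection{The optimal pinching constant}

Let $B^{2n}(r)$ be the open ball of radius $r$ about the origin.

\begin{theorem}\label{th:pinch}
\begin{enumerate}
\item[\bf (i)] If $D\in\mathscr D_n$ and $B^{2n}(r)\subset D\subset B^{2n}(R)$ with $R<\sqrt2\,r$, then $\partial D$ carries at least $n$ brake orbits.
\item[\bf (ii)] For $n\ge5$, statement {\rm (i)} becomes false if $\sqrt2$ is replaced by any larger number.
\end{enumerate}
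\end{theorem}

Only (ii) is new. Part (i) is Szulkin's theorem \cite{Sz} in our regularity class. We include its short proof, by the method of Ekeland and Lasry \cite{EL}, so that the two parts concern the same domains.

\subsection{Natural Hamiltonian systems}

The merging of brake orbits also occurs in Seifert's original analytic setting, if the period is bounded. For $n\ge3$ and $q=(q_1,q_2,q')\in\R^2\times\R^{n-2}$ put
$$
V_\varepsilon(q)=2q_1^2+2q_2^2+\tfrac12|q'|^2+\varepsilon\big(8q_1q_2^3-q_2|q'|^2\big).
$$
For small $\varepsilon$, the component $\Omega_\varepsilon$ of $\{V_\varepsilon\le\frac12\}$ containing $0$ is a convex body on which $V_\varepsilon''>0$. A brake orbit in $\Omega_\varepsilon$ is a periodic solution of $\ddot q=-\nabla V_\varepsilon(q)$ which starts at rest on $\partial\Omega_\varepsilon$.

\begin{theorem}\label{th:natural}
For every $T>4\pi$ there is $\varepsilon_T>0$ such that, for $0<\varepsilon<\varepsilon_T$ and every $n\ge3$, exactly three brake orbits in $\Omega_\varepsilon$ have minimal period at most $T$.
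\end{theorem}

A proof of Seifert's conjecture for natural systems is announced in the preprint \cite{GGP}. Theorem~\ref{th:natural} does not contradict the statement of that conjecture. It shows that for $n\ge4$ the periods of $n$ brake orbits cannot be bounded locally uniformly in the potential, even near a harmonic oscillator.

\vspace*{4pt}\noindent{\bf Organization of the paper.}\\
$\bullet$ Section~\ref{sec:prelim} introduces coordinates and solves a small divisor problem.\\
$\bullet$ Section~\ref{sec:four} proves Theorem~\ref{th:main} for $n=4$.\\
$\bullet$ Section~\ref{sec:high} proves Theorem~\ref{th:main} for $n>4$.\\
$\bullet$ Section~\ref{sec:rest} proves Theorems~\ref{th:pinch} and \ref{th:natural}.

\section{Preliminaries}\label{sec:prelim}

We shall use the following elementary fact without comment. Suppose that a continuous function is $C^2$, with bounded second derivatives, outside a submanifold of codimension at least two. Then it is locally $C^{1,1}$, and it is $C^2$ on any open set to which its second derivatives extend continuously. This follows by integrating along segments which miss the submanifold.

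\subsection{Coordinates}

In this section and the next, $n=4$. Let $Y=\{H_0=1\}$. The flow of $H_0$ is the circle action
$$
S_t(w,z)=(e^{it}w,e^{it/2}z),\qquad t\in\R/4\pi\Z .
$$
We identify a function on $Y$ with its extension which is homogeneous of degree two. If it is $S_t$-invariant, its Hamiltonian flow preserves $Y$. This flow also preserves $\{z=0\}$, the fixed point set of $S_{2\pi}$.

Let $\Pi=\one^\perp\subset\R^3$, and let $\alpha,\beta$ be an orthonormal basis of $\Pi$ with $\alpha$ proportional to $(1,\sqrt2,-1-\sqrt2)$. We regard $\T=\R^3/(\R\one+2\pi\Z^3)$ as a flat quotient of $\Pi$, with coordinates $q=(q_1,q_2)$ in this basis. Let $|q|$ be the distance to $0$. The injectivity radius of $\T$ exceeds $2$. Its characters are $e^{ik\cdot q}$ with $k\in\Pi\cap\Z^3$, and
\begin{equation}\label{e:dio}
|k\cdot\alpha|\ge c/|k|\qquad(0\ne k\in\Pi\cap\Z^3)
\end{equation}
because $\sqrt2$ is a quadratic irrational. In particular, the line $t\mapsto q+(t,0)$ in $\T$ is injective.

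On $Y^\circ=Y\cap\{w_1w_2w_3\ne0\}$ put $I_j=|w_j|^2/2$ and define the $S_t$-invariant functions
\begin{gather*}
a=I_1+I_2+I_3=1-\tfrac14|z|^2,\qquad P=(\alpha\cdot I,\ \beta\cdot I),\qquad p=P/a,\\
q=[\arg w]\in\T,\qquad \varphi=\tfrac13\textstyle\sum_j\arg w_j-2\arg z\in\R/\tfrac{2\pi}3\Z .
\end{gather*}
The last one is defined where $z\ne0$. There $\lambda_0|_Y=P\cdot dq+a\,d\varphi+2\,d\arg z$, and so
\begin{equation}\label{e:form}
\omega_0|_Y=dP\wedge dq+da\wedge d\varphi .
\end{equation}
The involution $\tau_0$ changes the signs of $q$ and $\varphi$. The function $P_1=\frac12\sum\alpha_j|w_j|^2$ is a quadratic form on $\C^4$. Its flow translates $q$ by $(t,0)$ and fixes $p,\varphi,a$.

We call $\varepsilon>0$ {\bf nonresonant} if the four frequencies $1+\varepsilon\alpha_1$, $1+\varepsilon\alpha_2$, $1+\varepsilon\alpha_3$, $\frac12$ of $H_0+\varepsilon P_1$ are positive and have pairwise irrational ratios. All small $\varepsilon$ outside a countable set are nonresonant.

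\subsection{Functions which are tame along an arc}

Consider the ellipse $\mathcal C=\{(t\one,z)\in Y\,|\,t,z\in\R\}$. Let $\Gamma\subset\mathcal C$ be the arc $t\ge0$, and put $\widehat\Gamma=\bigcup_tS_t\Gamma$. The end points of $\Gamma$ lie on $\{w=0\}$, and its midpoint lies on $E_0$. Let $d$ be the distance to $\Gamma$, let $s$ be the distance to the set of its end points, and put $\vartheta=d/s\le1$.

A {\bf slice} at $x\in\Gamma$ is a small smooth hypersurface of $Y$ which is transverse to the circle action and contains a neighbourhood of $x$ in $\mathcal C$.

\begin{definition}
{\rm Let $f$ be an $S_t$-invariant continuous function on $Y$ which is $C^2$ where $w\ne0$. We call $f$ {\bf tame} if, on a slice at each $x\in\Gamma$,
\begin{equation}\label{e:tame}
|D^kX^if|\le C\,s^{2-i-k}\,\vartheta^{9/4-k}\qquad(i+k\le2,\ s>0).
\end{equation}
Here $X$ is a smooth nonvanishing vector field on the slice which is tangent to $\mathcal C$.}
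\end{definition}

This does not depend on the choices. Two slices are identified along the circle orbits by a diffeomorphism fixing $\mathcal C$. Any other field has the form $X'=bX+B$, where $B$, and hence $[X,B]$, vanishes on $\mathcal C$. Thus $B$ and $[X,B]$ are $O(s\vartheta)$, and (\ref{e:tame}) for $X'$ follows from the product rule and $XBf=BXf+[X,B]f$.

\subsection{A family of time changes on the torus}

For $(q,\sigma)\in\T\times(0,1]$ we write
$$
r=\max\{|q|,\sigma\},\qquad \ell=\log(3/\sigma).
$$

\begin{lemma}\label{lem:torus}
There are smooth functions $\mu,U$ on $\T\times(0,1]$ and a function $\rho\in C^1(\T)$ with the following properties.
\begin{enumerate}
\item[\bf (i)] $U_{q_1}=\mu-1$, $U$ is odd in $q$, and $U(\cdot,1)=0$.
\item[\bf (ii)] $|\partial_q^k(\sigma\partial_\sigma)^iU|\le C\sigma^{-1/2-k}\ell$ for all $k,i\ge0$.
\item[\bf (iii)] $c\,r^{-3/2}\le\mu+\gamma\sigma\mu_\sigma\le C\,r^{-3/2}$ for $0\le\gamma\le2/5$.
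\item[\bf (iv)] $\mu(q,\sigma)=1/\rho(q)$ if $|q|\ge\sigma$. Moreover $\rho(0)=0$, and elsewhere $\rho$ is smooth and positive with $|\partial^k_q\rho|\le C|q|^{3/2-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth function $F$ on $[0,\infty)$ which equals $\frac12$ near $0$, is positive and nonincreasing on $[0,\frac12)$, is nonpositive on $[\frac12,1]$, vanishes on $[1,\infty)$, and satisfies $\int_0^1tF(t)\,dt=0$. Put
$$
M(t)=\int_0^1u^{1/2}F(ut)\,du=t^{-3/2}\int_0^tu^{1/2}F(u)\,du .
$$
We have $M(1)=\int_0^1(u^{-1/2}-\sqrt2)\,uF(u)\,du>0$. The sign and monotonicity conditions on $F$ now give
$$
0<M\le\tfrac13,\qquad F\le\tfrac32M,\qquad M(t)=M(1)\,t^{-3/2}\ \hbox{ for }t\ge1 .
$$
Define
$$
\mu(q,\sigma)=1+\int_\sigma^1t^{-5/2}F(|q|/t)\,dt=1-M(|q|)+\sigma^{-3/2}M(|q|/\sigma).
$$
Then $\mu+\gamma\sigma\mu_\sigma=1-M(|q|)+\sigma^{-3/2}(M-\gamma F)(|q|/\sigma)$, and $M-\gamma F\ge\frac25M$. This gives (iii). For $|q|\ge\sigma$ we get $\mu=1-M(|q|)+M(1)|q|^{-3/2}$, which equals $1$ if $|q|\ge1$. This gives (iv).

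The Fourier coefficients of $F(|q|/t)$ on $\T$ are $t^2\widehat F(tk)$, where $\widehat F$ is a real even Schwartz function with $\widehat F(0)=0$. Hence
$$
U(q,\sigma)=\int_\sigma^1t^{1/2}\sum_{k\ne0}\frac{\widehat F(tk)}{i\,k\cdot\alpha}\,e^{ik\cdot q}\,\frac{dt}t
$$
satisfies (i). By (\ref{e:dio}), the $O(K^2)$ numbers $k\cdot\alpha$ with $|k|\le K$ are $c/K$-separated. Therefore $\sum_{0<|k|\le K}|k\cdot\alpha|^{-1}\le CK\log(3K)$ for $K\ge1$. Summing over dyadic annuli we obtain
$$
\sum_{k\ne0}\frac{(1+t|k|)^{-3}}{|k\cdot\alpha|}\le C\,t^{-1}\log(3/t).
$$
Applying $t\partial_t$ or $t\partial_q$ to the integrand only replaces $\widehat F$ by another Schwartz function. So (ii) follows.
\end{proof}

\section{Proof of Theorem~\ref{th:main} for $n=4$}\label{sec:four}

For $n=4$ the number of brake orbits is the expected one. The point is that all four of them lie in $\{z=0\}$.

\subsection{Slowing the flow along the arc}

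\begin{proposition}\label{prop:slow}
There is a tame $\tau_0$-invariant function $f\in C^{1,1}(Y)$, equal to $P_1$ near $Y\cap(E_1\cup E_2\cup E_3)$, with the following property. For nonresonant $\varepsilon$, every periodic point of $H_0+\varepsilon f$ in $Y\cap L_0$ lies in $E_1\cup E_2\cup E_3\cup\widehat\Gamma$.
\end{proposition}

\begin{proof}
We shall obtain $f$ from $P_1$ by a canonical transformation with generating function $P_1'\,U(q,\sigma)$. The scale $\sigma$ depends on the point and tends to zero along the arc.

\vspace*{4pt}\noindent{\bf Step 1.} {\it The scale.}
Fix a smooth concave function $\Theta:[0,\infty)\to[0,1]$ with $\Theta(u)=2u$ near $0$ and $\Theta=1$ on $[1,\infty)$. For $x\in\R^3$ and $a\in[0,1]$ put
$$
W=100x_2^2+(1-a)^3(1-\cos3x_3),\qquad u=x_1^2+e^{1-1/W},\qquad\sigma=\Theta(u)^{1/5},
$$
where the exponential is $0$ if $W=0$. By concavity, $\min\{u,1\}\le\sigma^5\le2u$, and
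\begin{equation}\label{e:gamma}
0\le \frac{x_1\sigma_{x_1}}\sigma=\frac{2x_1^2\Theta'(u)}{5\Theta(u)}\le\frac25\qquad(\sigma>0).
\end{equation}
If $u<1$, then $|x_1|<1$ and $|x_2|<1/10$.

We say that a function of $(q,x,a)$ has {\bf order} $m$ if the following holds on $\{0<u\le1\}$. After $k$ differentiations in $q$, $i$ differentiations in $x_1$ and any number of differentiations in $(x_2,x_3,a)$, the function is $O(\sigma^{m-k-5i/2}\ell^N)$.

Clearly $x_1$ has order $5/2$. The derivatives of $t=e^{1-1/W}$ are $O\big(t(1+\log\frac1t)^N\big)$, and $t\le u$. Hence $u$ has order $5$ and $\sigma$ has order $1$. By Lemma~\ref{lem:torus}(i),(ii), the functions $\mu$, $U_{q_2}$ and $U_\sigma$, evaluated at $(q,\sigma)$, have order $-3/2$.

\vspace*{4pt}\noindent{\bf Step 2.} {\it Definition of $f$.}
For a small constant $0<\eta\le1/10$ define $G=G_{q,a}:\R^3\to\R^3$ by
\begin{gather*}
G(x)=\big(x_1\mu,\ x_2+\eta R_2,\ x_3+\eta R_3\big),\\
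R_2=x_1U_{q_2},\qquad R_3=-x_1U_\sigma\cdot(a\sigma_a-x_1\sigma_{x_1}-x_2\sigma_{x_2}),
\end{gather*}
and by $G(x)=x$ where $\sigma=0$. The functions $G_1=x_1\mu$ and $R=(R_2,R_3)$ have order $1$ and do not depend on $\eta$. So $G$ is continuous in $(q,x,a)$ and $G-{\rm id}$ is bounded. Moreover, $G$ is the identity on $\{x_1=0\}$ and on $\{u\ge1\}$, and it preserves the sign of $x_1$.

By (\ref{e:gamma}) and Lemma~\ref{lem:torus}(iii), $\partial_1G_1\ge c\,r^{-3/2}$ where $\sigma>0$. Writing $\partial'$ for the derivative in $(x_2,x_3)$, we have
$$
\det DG=\partial_1G_1\cdot\det\Big(1+\eta\Big[\partial'R-\frac{\partial_1R\;\partial'G_1}{\partial_1G_1}\Big]\Big).
$$
If $|q|\ge\sigma$, then $\partial'G_1=0$ by Lemma~\ref{lem:torus}(iv). Otherwise $\partial_1G_1\ge c\,\sigma^{-3/2}$. In both cases the square bracket is $O(\sigma\ell^N)$, and so it is bounded. For small $\eta$ we conclude that
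\begin{equation}\label{e:jac}
\det DG\ge c\,r^{-3/2}\qquad(\sigma>0).
\end{equation}
Thus $G$ is a proper local diffeomorphism of each half-space $\{\pm x_1>0\}$ to itself, hence a diffeomorphism. It follows that $G$ is a homeomorphism of $\R^3$. Its inverse is continuous in all variables and smooth where $\sigma>0$.

Let $g(q,y,a)$ be the first component of $x=G_{q,a}^{-1}(y)$. From now on $\sigma$, $u$ and $r$ are evaluated at this point $x$. The map $G$ commutes with the translation by $2\pi/3$ in the third variable, so we may define
\begin{equation}\label{e:f}
f=\eta\,a\,g(q,y,a),\qquad y=(p_1/\eta,\ p_2,\ \varphi).
\end{equation}
At $a=1$ the scale $\sigma$ does not depend on $x_3$, and hence $g$ does not depend on $y_3$. So $f$ is defined on all of $Y^\circ$. It is $\tau_0$-invariant, since $U$ is odd in $q$ and $\sigma$ is even in $x_3$.

If $|y_1|\ge1$ or $|y_2|\ge1/10$, then $G(y)=y$ and $f=P_1$. Since $I_j/a=\frac13+p_1\alpha_j+p_2\beta_j$, we have $f=P_1$ unless $I_j\ge a/8$ for all $j$. We extend $f$ to $Y$ by $P_1$.

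\vspace*{4pt}\noindent{\bf Step 3.} {\it Estimates.}
Put $\Delta=|q|+|p|+(1-a)^3(1-\cos3\varphi)$. We claim that, if $\eta$ is fixed small enough, then for $|p|\le1$
\begin{equation}\label{e:g}
|\partial_{q,p}^k\,\partial_{\varphi,a}^l\,g|\le C\Delta^{9/4-k}\qquad(k\le2,\ l\ge0).
\end{equation}
We first prove this with $r$ in place of $\Delta$, at the points where $r>0$. If $u>1$, then $g=y_1$ nearby and $r\ge1$, so there is nothing to prove. Let $u\le1$.

On the open set $\{|q|>\sigma\}$, which includes the points with $\sigma=0$ and $q\ne0$, we have
\begin{equation}\label{e:outer}
g=\rho(q)\,y_1 .
\end{equation}
Here $|y_1|\le C\sigma^{5/2}|q|^{-3/2}\le C|q|$, so Lemma~\ref{lem:torus}(iv) gives the bound $Cr^{5/2-k}$.

Now take a point with $|q|\le\sigma=\sigma_0$. Measure $q$ and $y_1$ in units of $\sigma_0$, and $x_1$ in units of $\sigma_0^{5/2}$. In these units, all derivatives of the map $(q,x,a)\mapsto(q,G,a)$ at the point are $O(\ell^N)$, and its Jacobian is at least $c$ by (\ref{e:jac}). Hence all derivatives of the inverse map are $O(\ell^N)$. In the original units this gives the bound $C\sigma^{5/2-k}\ell^N\le Cr^{9/4-k}$.

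It remains to show that $r\le C\Delta$. We may assume $\sigma>|q|$. If $x_1^2\ge u/2$, then $|y_1|=|x_1|\mu\ge c\,\sigma$. Otherwise $e^{1-1/W}\ge\sigma^5/4$, and so $W(x_2,x_3,a)\ge c/\ell$. Since $(y_2,y_3)-(x_2,x_3)=O(\eta\sigma\ell^N)$, for small $\eta$ we get
$$
C\Delta\ge W(y_2,y_3,a)\ge c/(2\ell)\ge c'\sigma .
$$
This proves (\ref{e:g}) where $r>0$. The set $\{r=0\}=\{\Delta=0\}$ lies in the submanifold $\{q=0,\ p=0\}$ of codimension four. So the derivatives in (\ref{e:g}) exist and are continuous everywhere.

\vspace*{4pt}\noindent{\bf Step 4.} {\it The function $f$ is $C^{1,1}$ and tame.}
Every circle orbit in $Y^\circ$ meets the hypersurface $\{w_1w_2w_3>0\}$ transversally. On this hypersurface $(q,p,z)$ are local coordinates, and $\varphi=-2\arg z$.

Because of the factor $(1-a)^3$ in $W$, we have $\partial_aG=0$ at $a=1$. Hence $g_a=0$ at $a=1$, first where $\sigma>0$ and then everywhere by continuity. Taylor's formula gives
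$$
g=g|_{a=1}+\frac{|z|^4}{16}\int_0^1(1-t)\,g_{aa}\big(q,y,1-t(1-a)\big)\,dt .
$$
The first term does not depend on $z$. The integral satisfies (\ref{e:g}), since $\Delta$ is nonincreasing in $a$. Each derivative in $z$ costs at most a factor $|z|^{-1}$. Therefore $f$ is $C^2$ on $Y^\circ$, including the points with $z=0$, and
$$
|\partial_{q,p}^k\partial_z^lf|\le C\Delta^{9/4-k}\qquad(k+l\le2).
$$
Near an interior point of $\Gamma$ our hypersurface is a slice, and $\Gamma=\{q=0,\ p=0,\ z\in\R\}$. There $\Delta=|q|+|p|+(|z|^6-{\rm Re}\,z^6)/64\le Cd$. So (\ref{e:tame}) holds with $X=\partial/\partial({\rm Re}\,z)$.

At the end points we use the slices $\{\pm z>0\}$, with coordinate $w$. There $\Gamma$ is the ray $\R_{\ge0}\one$, the distance $s$ is comparable to $|w|$, and $a=|w|^2/2$. The functions $q,p,\varphi$ are homogeneous of degree zero in $w$, and smooth on the cone $\{I_j\ge a/8>0\ \hbox{for all }j\}$. So (\ref{e:f}) and (\ref{e:g}) give $|D^kf|\le Cs^{2-k}$ for $k\le2$. This shows that $f\in C^{1,1}(Y)$ and that $df=0$ on $\{w=0\}$. It also proves (\ref{e:tame}) outside a thin cone around the ray.

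Inside that cone, let $X$ be the constant field $\one$. Let $\chi$ be any of the components of $q,p,\varphi$, lifted to a real function vanishing on the ray. Then $X^i\chi$ is homogeneous of degree $-i$ and vanishes on the ray. Hence
$$
X^i\chi=O(\vartheta s^{-i}),\qquad D^k\chi=O(s^{-k}),\qquad\Delta\le C\vartheta .
$$
The chain rule and (\ref{e:g}) now give (\ref{e:tame}).

\vspace*{4pt}\noindent{\bf Step 5.} {\it The periodic orbits.}
Let $H=H_0+\varepsilon f$. Its vector field is Lipschitz, so solutions are unique. We divide $Y$ into three invariant sets.

\vspace*{3pt}\noindent{\bf Case 1.} On $Y\setminus Y^\circ$ we have $df=dP_1$. So this set is invariant and the flow on it is linear. As $\varepsilon$ is nonresonant, its periodic points lie on $E_1\cup E_2\cup E_3$ or on the circle $Y\cap\{w=0\}\subset\widehat\Gamma$.

\vspace*{3pt}\noindent{\bf Case 2.} Consider
$$
\mathcal T=Y^\circ\cap\{\sigma=0\}=Y^\circ\cap\{p=0,\ |z|^6(1-\cos3\varphi)=0\}.
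$$
On $\mathcal T$ we have $f=P_1=0$ and $df=\rho(q)\,dP_1$, by (\ref{e:outer}) if $q\ne0$ and by Step~4 if $q=0$. The flows of $H_0$ and $P_1$ commute and preserve $\mathcal T$. So $\mathcal T$ is invariant, and $\dot q=(\varepsilon\rho(q),0)$ on it. Thus $q$ moves monotonically along an injective line, and a periodic point must have $q=0$. A real point of $\mathcal T$ with $q=0$ has the form $(t\one,z)$, with $t>0$ or $z=0$. In both cases it lies in $\widehat\Gamma$.

\vspace*{3pt}\noindent{\bf Case 3.} The remaining set $Y^\circ\setminus\mathcal T$ is invariant as well. Where $z\ne0$, put $P'=(\eta ax_1,ax_2)$ and $\varphi'=x_3$. Regard
$$
K=P_1'\,U(q,\sigma)
$$
as a function of $(q,P',\varphi',a)$. Since $U_{q_1}=\mu-1$, the equation $y=G(x)$ says exactly that
$$
P=P'+K_q,\qquad\varphi=\varphi'-K_a .
$$
Define $q'=q+K_{P'}\in\T$ and $a'=a-K_{\varphi'}$. Then
$$
dK=(P-P')\cdot dq+(q'-q)\cdot dP'+(a-a')\,d\varphi'+(\varphi'-\varphi)\,da .
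$$
Taking the exterior derivative gives $dP\wedge dq+da\wedge d\varphi=dP'\wedge dq'+da'\wedge d\varphi'$. By (\ref{e:form}), the primed functions are local Darboux coordinates on the space of circle orbits. Moreover $f=P_1'$. Along the flow of $H$ we therefore have
$$
q'(t)=q'(0)+(\varepsilon t,0).
$$
The function $K_{P'}=(U+x_1U_\sigma\sigma_{x_1},\ \eta x_1U_\sigma\sigma_{x_2})$ does not depend on $\varphi$ at $a=1$. So $q'$ is continuous on all of $Y^\circ\setminus\mathcal T$, and the last identity extends to $z=0$ by continuity. Hence this set contains no periodic point.
\end{proof}

\subsection{Collapsing the arc}

We first work in $\R^6=\R^2\times\C^2$, with coordinates $x=(v,\xi,\zeta)$ and symplectic form $\omega=dv\wedge d\xi+\omega_0$. Put
$$
\Gamma_0=[-1,1]\times\{0\}\times\{0\},\qquad\tau(x)=(v,-\xi,\bar\zeta),\qquad\iota(x)=(-v,-\xi,\zeta).
$$

\begin{lemma}\label{lem:model}
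There is a symplectomorphism $\Psi:\R^6\setminus\{0\}\to\R^6\setminus\Gamma_0$ which commutes with $\tau$ and $\iota$, is the identity for $|x|\ge3$, and has the following property. Let $f$ be $C^2$ outside the end points of $\Gamma_0$, and let it satisfy {\rm(\ref{e:tame})} on $\{|x|\le2\}$ with respect to $\Gamma_0$ and $X=\partial_v$. Then, near the origin,
\begin{equation}\label{e:collapse}
|D^k(f\circ\Psi)(x)|\le C|x|^{2-k}\qquad(k=0,1,2).
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} {\it The map.}
Choose a smooth odd function $b$ with $b'\le1$, $b<0$ on $(0,1)$, $b(v)=-v/8$ near $0$, and $b(v)=v-1$ for $v\ge1/3$. Then $|b(v)-v|\le1$. Let $0\le\chi\le1$ be a smooth radial function which equals $1$ for $|x|\le2$ and $0$ for $|x|\ge3$. Let $Z$ be the sum of the radial field $x\cdot\partial_x$ and the Hamiltonian vector field of $\chi(x)\,\xi\,(v-b(v))$.

The flow $Z_t$ of $Z$ is complete, commutes with $\tau$ and $\iota$, and satisfies $Z_t^*\omega=e^{2t}\omega$. For $|x|\le2$,
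\begin{equation}\label{e:Z}
Z=b(v)\,\partial_v+(2-b'(v))\,\xi\,\partial_\xi+\zeta\cdot\partial_\zeta .
\end{equation}
Since $X_\chi$ is tangent to the spheres about the origin, we have everywhere
$$
Z(|x|^2/2)=|x|^2+\chi\cdot\big(v(b-v)+(1-b')\xi^2\big)\ge|x|^2-|x| .
$$
So a forward orbit either tends to infinity or stays in the closed unit ball. By (\ref{e:Z}), the second case occurs exactly for the points of $\Gamma_0$. Therefore
$$
\Psi(x)=Z_{-t}(e^tx)\qquad(e^t|x|\ge3)
$$
is a well-defined symplectomorphism onto $\R^6\setminus\Gamma_0$. It has the required symmetries and is the identity for $|x|\ge3$.

\vspace*{4pt}\noindent{\bf Step 2.} {\it The estimate.}
We have $\Psi(e^{-t}x)=Z_{-t}(x)$ near the sphere $|x|=4$. In a fixed time, the backward flow carries this sphere to a compact set $\mathcal K\subset\{|x|<2\}\setminus\Gamma_0$. Put $\delta=e^{-t}$. It suffices to show that
\begin{equation}\label{e:goal}
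|D^k(f\circ Z_{-t})|\le C\delta^2\quad\hbox{on }\mathcal K\qquad(k\le2,\ t\ge0).
\end{equation}
Let $\phi_t$ be the flow of $\dot v=-b(v)$. By (\ref{e:Z}), on $\{|x|<2\}$
$$
Z_{-t}(x)=\big(\phi_t(v),\ \nu_t(x)\big),\qquad\nu_t(x)=\big(\delta^2\xi/\phi_t'(v),\ \delta\zeta\big).
$$
The cases $v\ge0$ and $v\le0$ are symmetric, so let $v\ge0$. Near a point with $v\ge1/2$, this map is the homothety of ratio $\delta$ centred at the end point $(1,0,0)$. Then (\ref{e:goal}) follows from $|D^kf|\le Cs^{2-k}$.

Now let $0\le v\le1/2$. Put $m=1-\phi_t(v)$ and $\Lambda=m/\delta\ge1/2$. Fix $v_0>0$ such that $b$ is linear on $[-2v_0,2v_0]$. Write $t=t_1+t_2+t_3$, where $t_1,t_2,t_3$ are the times which the orbit of $v$ spends in $[0,v_0]$, $[v_0,\frac12]$ and $[\frac12,1)$. The time $t_2$ is bounded. Near $v$, the map $\phi_t$ is the composition of multiplication by $e^{t_1/8}$, of $\phi_{t_2}$, and of an affine map of slope $e^{-t_3}$. Also $m$ is comparable to $e^{-t_3}$, and $\Lambda$ to $e^{t_1}$. Hence
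\begin{equation}\label{e:phi}
\phi_t'\ge c\,m\Lambda^{1/8},\qquad|\phi_t^{(i)}|\le C\,m\Lambda^{i/8}\quad(i=1,2,3).
\end{equation}
It follows that $\delta^2/\phi_t'$ and its first two derivatives are $O(\delta^2m^{-1}\Lambda^{1/8})=O(\delta)$. So $\nu_t$ and its first two derivatives are $O(\delta)$.

At the point $Z_{-t}(x)$ we thus have $d\le C\delta$, $m\le s\le Cm$ and $\vartheta\le C/\Lambda$. So (\ref{e:tame}) gives
$$
|D^k\partial_v^if|\le C\,\delta^2\Lambda^{-1/4}\,m^{-i}\delta^{-k}\qquad(i+k\le2).
$$
In the chain rule, the derivative $\partial_{\xi,\zeta}^k\partial_v^if$ is multiplied by $k$ derivatives of $\nu_t$ and by $i$ derivatives of $\phi_t$, the latter of total order at most two. By (\ref{e:phi}) this factor is at most $C\delta^km^i\Lambda^{1/4}$. This proves (\ref{e:goal}).
\end{proof}

\begin{proposition}\label{prop:collapse}
There is a diffeomorphism $\Phi:Y\setminus E_0\to Y\setminus\widehat\Gamma$ which preserves $\lambda_0$, commutes with $S_t$ and $\tau_0$, and is the identity near $Y\cap(E_1\cup E_2\cup E_3)$, such that the following holds. For every tame $f$, the function $f\circ\Phi$, extended by zero, belongs to $C^{1,1}(Y)$, and its differential vanishes on $Y\cap E_0$.
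\end{proposition}

\begin{proof}
Choose an embedding $\gamma:[-5,5]\to\mathcal C$ with $\gamma([-1,1])=\Gamma$ and $\gamma(-v)=S_{2\pi}\gamma(v)$. For small $(\xi,\zeta)$, let $\kappa_0(v,\xi,\zeta)$ be the radial projection to $Y$ of
$$
\gamma(v)+i\xi\,\gamma'(v)/|\gamma'(v)|^2+(\zeta_1\alpha+\zeta_2\beta,\ 0).
$$
This map intertwines $\tau$ with $\tau_0$ and $\iota$ with $S_{2\pi}$, and $\kappa_0^*\omega_0=\omega$ along the $v$-axis. Apply Moser's argument to $\kappa_0^*\omega_0-\omega$, with the primitive given by radial contraction in $(\xi,\zeta)$. This primitive vanishes on the axis, is $\iota$-invariant and changes sign under $\tau$. So the resulting isotopy fixes the axis and commutes with both involutions.

Composing with $(v,\xi,\zeta)\mapsto(v,c^2\xi,c\zeta)$ for a small $c>0$, we obtain an equivariant embedding $\kappa$ of $\mathbb B=\{|x|<4\}$ into $Y$ with $\kappa(v,0,0)=\gamma(v)$ and $\kappa^*\omega_0=c^2\omega$. In particular $\kappa$ is transverse to the circle action. The formula $(t,x)\mapsto S_t\kappa(x)$ therefore defines a local diffeomorphism
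$$
(\R/4\pi\Z\times\mathbb B)\big/\big((t,x)\sim(t+2\pi,\iota x)\big)\longrightarrow Y .
$$
If $S_t\gamma(v)=\gamma(v')$, then either $t=0$ and $v'=v$, or $t=2\pi$ and $v'=-v$. By compactness, the map is injective when $c$ is small. Its image is then a neighbourhood of $\widehat\Gamma$ whose closure misses $E_1\cup E_2\cup E_3$.

In these coordinates $\widehat\Gamma=\{x\in\Gamma_0\}$, $Y\cap E_0=\{x=0\}$ and $\tau_0(t,x)=(-t,\tau x)$. Moreover $\lambda_0=dt+\lambda$, where $\lambda=\kappa^*\lambda_0$. Let $\Psi$ be as in Lemma~\ref{lem:model}. The form $\lambda-\Psi^*\lambda$ is closed on the simply connected set $\mathbb B\setminus\{0\}$. So it equals $d\theta$ for a unique function $\theta$ vanishing for $|x|\ge3$. By uniqueness, $\theta\circ\iota=\theta$ and $\theta\circ\tau=-\theta$. Hence
$$
\Phi(t,x)=(t+\theta(x),\ \Psi(x)),
$$
extended by the identity, is a well-defined diffeomorphism which preserves $\lambda_0$ and has the required symmetries. Since $f$ does not depend on $t$, the last assertion follows from (\ref{e:collapse}) applied to $f\circ\kappa$.
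\end{proof}

\subsection{Completing the proof for $n=4$}

Take $f$ from Proposition~\ref{prop:slow}. Extend $\Phi$ homogeneously of degree one. The extension preserves $\lambda_0$ and $H_0$, and so it is symplectic. Put $h=f\circ\Phi$ on $\C^4\setminus E_0$ and $h=0$ on $E_0$. Then $h$ is homogeneous of degree two and invariant under $\tau_0$ and $S_t$. It is $C^2$ outside $E_0$, because $\widehat\Gamma$ contains $Y\cap\{w=0\}$. Its gradient is Lipschitz by Proposition~\ref{prop:collapse}. Hence $D_\varepsilon\in\mathscr D_4$ for small $\varepsilon$.

Let $\varepsilon$ be nonresonant. By homogeneity, the orbits of $H_0+\varepsilon h$ on $\partial D_\varepsilon$ are the rescaled orbits on $Y$. We have $dh=0$ on $E_0$, and $h=P_1$ near $Y\cap E_j$ for $j=1,2,3$. So the four circles $Y\cap E_j$ are brake orbits. Outside $E_0$,
$$
H_0+\varepsilon h=(H_0+\varepsilon f)\circ\Phi .
$$
If $x\in(Y\cap L_0)\setminus E_0$ is a periodic point, then $\Phi(x)\in(Y\cap L_0)\setminus\widehat\Gamma$ is a periodic point of $H_0+\varepsilon f$. By Proposition~\ref{prop:slow}, $\Phi(x)$ lies on $E_1\cup E_2\cup E_3$, and therefore so does $x$. \qed

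\section{Proof of Theorem~\ref{th:main} for $n>4$}\label{sec:high}

Let $h$ be the function on $\C^4$ constructed above. It is even in $z$, being $S_{2\pi}$-invariant. We let the real orthogonal group $O(n-3)$ act on the variable ${\bf z}\in\C^{n-3}$, and we identify $\C^4$ with $\C^3\times\C e_1$.

\begin{lemma}\label{lem:ext}
The function $h$ has an extension $\tilde h$ to $\C^n$ which is homogeneous of degree two, is invariant under $\tau_0$ and $O(n-3)$, has Lipschitz gradient, and is $C^2$ outside $E_0$.
\end{lemma}

\begin{proof}
Put $Q=\sum_j{\bf z}_j^2$, so that $|Q|\le|{\bf z}|^2$. Let $\chi$ be a smooth function on $[0,1]$ which equals $0$ near $0$ and $1$ near $1$. For a function $F(w,z)$ which is even in $z$, and for ${\bf z}\ne0$, define
\begin{align*}
\mathcal PF(w,{\bf z})&=\frac1{2\pi}\int_0^{2\pi}\Big(1+\frac{2\,{\rm Re}(Qe^{-2i\theta})}{|{\bf z}|^2}\Big)F(w,|{\bf z}|e^{i\theta})\,d\theta,\\
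\mathcal EF(w,{\bf z})&=\mathcal PF(w,{\bf z})+\chi\big(|Q|/|{\bf z}|^2\big)\Big(F(w,\sqrt Q)-\mathcal PF(w,\sqrt Q\,e_1)\Big).
\end{align*}
The choice of the square root does not matter. Put $\mathcal EF(w,0)=F(w,0)$ and $\tilde h=\mathcal Eh$. Then $\tilde h$ extends $h$, has the required homogeneity and symmetries, and is $C^2$ where ${\bf z}\ne0$.

The linear operator $\mathcal E$ fixes the functions of $w$ alone. It sends $|z|^2$, $z^2$ and $\bar z^2$ to $|{\bf z}|^2$, $Q$ and $\bar Q$, so it maps quadratic forms in $z$ to quadratic forms in ${\bf z}$. Locally, $\mathcal EF$ is a superposition of terms $c_0({\bf z})F(w,c_1({\bf z}))$, where $c_i$ is smooth and homogeneous of degree $i$, and $0<|c_1|\le|{\bf z}|$. Hence, if $F$ and $DF$ vanish on $\{z=0\}$, then
\begin{equation}\label{e:ext}
|D^k\mathcal EF(w,{\bf z})|\le C|{\bf z}|^{2-k}\sup_{0<|z|\le|{\bf z}|}|D^2F(w,z)|\qquad(k\le2).
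\end{equation}

Apply this for $w\notin\C\one$ to $F=h(w,z)-h(w,0)$. It shows that $D^2\tilde h$ is bounded on $\{{\bf z}\ne0\}$, so $\nabla\tilde h$ is Lipschitz. Next let $w_0\notin\C\one$, and let $B(z)$ be the quadratic term of the Taylor expansion of $h(w_0,\cdot)$ at $0$. For $F=h(w,z)-h(w,0)-B(z)$, the Hessian $D^2F$ is continuous near $(w_0,0)$ and vanishes at that point. By (\ref{e:ext}), $D^2\mathcal EF\to0$ as $(w,{\bf z})\to(w_0,0)$. So the Hessian of $\tilde h=h(w,0)+\mathcal EB+\mathcal EF$ extends continuously to $\C^n\setminus E_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For small nonresonant $\varepsilon$, the function $H=H_0+\varepsilon\tilde h$ defines a domain in $\mathscr D_n$, and its flow commutes with $O(n-3)$. The subspace $\C^4$ is the fixed point set of ${\rm diag}(1,-1,\dots,-1)\in O(n-3)$. So it is invariant, and the flow on it is that of $H_0+\varepsilon h$.

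Every point of $L_0$ is moved into $\C^4\cap L_0$ by an element of $O(n-3)$. Therefore every brake orbit is the image of one of the four brake orbits of Section~\ref{sec:four} under such an element. These four orbits lie in $\{{\bf z}=0\}$, which $O(n-3)$ fixes pointwise. So there are no others.
\end{proof}

\section{Proofs of Theorems~\ref{th:pinch}, \ref{th:natural}}\label{sec:rest}

\subsection{Proof of Theorem~\ref{th:pinch}}

The ellipsoid $\{H_0<1\}$ has semi-axes $\sqrt2$ and $2$. So (ii) follows from Theorem~\ref{th:main} by letting $\varepsilon\to0$.

For (i) we use the dual principle in the form of \cite[\S4.1]{JL}. Let $\mathcal F$ be the Hilbert space of $W^{1,2}$ loops $u=\sum_{j\ne0}e^{2\pi ijt}u_j$ with $u_j\in L_0$. Put
$$
A(u)=\pi\sum_jj|u_j|^2,\qquad\mathcal A=\{A=1\},\qquad I(u)=\int_0^1H^*(-i\dot u)\,dt .
$$
The Legendre transform $H^*$ is $C^{1,1}$ and uniformly convex, and $r^2|y|^2/4\le H^*(y)\le R^2|y|^2/4$. A critical point $u$ of $I|_{\mathcal A}$ with value $c$ gives a brake orbit $t\mapsto\sqrt c\,u(t/c)+b$ on $\partial D$, for some $b\in L_0$. This is Step~3 of \cite[\S4.1]{JL}, which uses only the Lagrange multiplier equation.

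The functional $I|_{\mathcal A}$ satisfies the Palais--Smale condition. Indeed, suppose that $I(u_k)$ is bounded and $I'(u_k)-c_kA'(u_k)\to0$. Then $u_k$ is bounded, and pairing with $u_k$ shows that $c_k$ is bounded. Since $A'$ is compact and $I'$ is strongly monotone, a subsequence of $(u_k)$ converges.

If $u\in\mathcal A$ has period $1/k$, then $\|\dot u\|_{L^2}^2\ge4\pi k$, and so $I(u)\ge k\pi r^2$. Thus all loops in $\mathcal A\cap\{I<2\pi r^2\}$ have minimal period $1$, and the involution $u\mapsto u(\cdot+\frac12)$ acts freely on this set. The set contains the $(n-1)$-sphere $\{e^{2\pi it}v\,|\,v\in L_0,\ \pi|v|^2=1\}$, on which $I\le\pi R^2$ and the involution is the antipodal map. The Lusternik--Schnirelmann theorem for the $\Z_2$-genus therefore gives at least $n$ pairs of critical points in this set.

The corresponding brake orbits are traversed once and start on $L_0$. A brake orbit has only two such parametrizations, which differ by half a period. So different pairs give different orbits. \qed

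\subsection{Proof of Theorem~\ref{th:natural}}

We show that for $n=3$ there are exactly three such orbits, and that they lie in $\{q_3=0\}$. The general case then follows from the $O(n-2)$-symmetry, as in Section~\ref{sec:high}.

\vspace*{4pt}\noindent{\bf Step 1.} {\it The averaged potential.}
For $x\in S^2$, let $q(t;x,\varepsilon)$ be the solution which starts at rest at the point of $\partial\Omega_\varepsilon$ on the ray through $(x_1/2,x_2/2,x_3)$. Then
$$
q(t;x,0)=(\tfrac12x_1\cos2t,\ \tfrac12x_2\cos2t,\ x_3\cos t).
$$
The mean value of $8q_1q_2^3-q_2q_3^2$ along this solution is $F(x)/16$, where
$$
F(x)=3x_1x_2^3-2x_2x_3^2 .
$$

Where $x_3\ne0$ we substitute $x_3^2=1-x_1^2-x_2^2$ and find
$$
F_{x_1}=x_2(3x_2^2+4x_1),\qquad F_{x_2}=9x_1x_2^2+2x_1^2+6x_2^2-2 .
$$
If $x_2=0$, then $F_{x_2}=2x_1^2-2<0$. If $3x_2^2=-4x_1$, then $F_{x_2}=-2(5x_1^2+4x_1+1)<0$. So all critical points of $F|_{S^2}$ lie on the circle $x_3=0$.

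They are the two points $(\pm1,0,0)$ and the four points $(\pm\frac12,\pm\frac{\sqrt3}2,0)$. The latter are nondegenerate along the circle. They are also nondegenerate across it, since the coefficient of $x_3^2$ in the expansion of $F$ along a meridian is $-2x_2(1\pm\frac98)\ne0$. At $(\pm1,0,0)$, the leading part of the gradient in the coordinates $(x_2,x_3)$ is $(\pm9x_2^2-2x_3^2,\ -4x_2x_3)$. So near these two points
\begin{equation}\label{e:cubic}
|\nabla F|\ge c\,(x_2^2+x_3^2).
\end{equation}

\vspace*{4pt}\noindent{\bf Step 2.} {\it Returns to rest near the time $2\pi k$.}
Fix an integer $k\ge1$. By the implicit function theorem, the equation $\langle\dot q(t),\nabla V_0(q(0))\rangle=0$ has a unique solution $t=t_k(x,\varepsilon)$ near $2\pi k$. We can write $\dot q(t_k)=\varepsilon R_k(x,\varepsilon)$ with $R_k$ smooth. By variation of constants, $R_k(\cdot,0)$ is $-2\pi k$ times the gradient of $F/16$, regarded as a function on the ellipsoid $\partial\Omega_0$. So, for small $\varepsilon$, the zeros of $R_k(\cdot,\varepsilon)$ are close to the six critical points.

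Near each nondegenerate critical point there is exactly one zero. It lies on $x_3=0$ by the symmetry $q_3\mapsto-q_3$.

The perturbation $V_\varepsilon-V_0$ vanishes to third order along the $q_1$-axis. Hence the $1$-jet of $x\mapsto\dot q(t_k)$ at $(\pm1,0,0)$ is the same as for $\varepsilon=0$, that is, zero. It follows that $|R_k(x,\varepsilon)-R_k(x,0)|\le C\varepsilon(x_2^2+x_3^2)$. By (\ref{e:cubic}), each of these two points is the only zero in a fixed neighbourhood of it.

So $R_k(\cdot,\varepsilon)$ has exactly six zeros for $1\le k\le T/\pi$ and small $\varepsilon>0$. A solution which is at rest at the times $0$ and $t_1$ is also at rest at the time $kt_1$. Therefore the six zeros are the same for all these $k$.

\vspace*{4pt}\noindent{\bf Step 3.} {\it The count.}
Each of the six zeros gives a rest point of a brake orbit in $\{q_3=0\}$, of minimal period at most $2t_1<T$. Conversely, let $\varepsilon_i\to0$, and let $x^i\in S^2$ give rest points of brake orbits in $\Omega_{\varepsilon_i}$ with minimal periods $T_i\le T$. Along a subsequence, $T_i$ converges to a positive period of an unperturbed solution, that is, to $\pi k$ with $1\le k\le T/\pi$. Then $2T_i=t_k(x^i,\varepsilon_i)$ for large $i$, and $x^i$ is one of the six zeros.

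Thus, for small $\varepsilon$, the brake orbits of minimal period at most $T$ have six rest points in all. Each of them has exactly two, so there are exactly three such orbits. \qed

\begin{thebibliography}{99}

\bibitem{BHS} L. Buhovsky, V. Humili\`ere and S. Seyfaddini, A $C^0$ counterexample to the Arnold conjecture, {\it Invent. Math.} {\bf 213} (2018), 759--809.

\bibitem{CE} K. Cieliebak and Y. Eliashberg, {\it From Stein to Weinstein and Back}, Amer. Math. Soc., Providence, 2012.

\bibitem{CGG} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures, arXiv:2410.13093.

\bibitem{EL} I. Ekeland and J.-M. Lasry, On the number of periodic trajectories for a Hamiltonian flow on a convex energy surface, {\it Ann. of Math.} {\bf 112} (1980), 283--319.

\bibitem{GGP} R. Giamb\`o, F. Giannoni and P. Piccione, Multiple orthogonal geodesic chords and a proof of Seifert's conjecture on brake orbits, arXiv:2002.09687.

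\bibitem{Pre} {\it Hamiltonian diffeomorphisms with one or two fixed points}, preprint, arXiv:2612.09909.

\bibitem{Ji} H. Jiao, A smooth Hamiltonian diffeomorphism with two fixed points on $S^2\times S^2$, arXiv:2609.33626.

\bibitem{JL} R. Jin and G. Lu, Representation formula for symmetric symplectic capacity and applications, arXiv preprint (2019), version of April 16, 2020.

\bibitem{KKK} J. Kim, S. Kim and M. Kwon, Equivariant wrapped Floer homology and symmetric periodic Reeb orbits, arXiv:1811.08099.

\bibitem{LZ} C. Liu and D. Zhang, Seifert conjecture in the even convex case, {\it Comm. Pure Appl. Math.} {\bf 67} (2014), 1563--1604.

\bibitem{LX} P. Liu and D. Xie, Multiplicity of brake Reeb orbits on real prequantization bundles, arXiv:2610.29917.

\bibitem{LZZ} Y. Long, D. Zhang and C. Zhu, Multiple brake orbits in bounded convex symmetric domains, {\it Adv. Math.} {\bf 203} (2006), 568--635.

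\bibitem{Ox} J. C. Oxtoby, Stepanoff flows on the torus, {\it Proc. Amer. Math. Soc.} {\bf 4} (1953), 982--987.

\bibitem{Ra} P. H. Rabinowitz, On the existence of periodic solutions for a class of symmetric Hamiltonian systems, {\it Nonlinear Anal.} {\bf 11} (1987), 599--611.

\bibitem{Se} H. Seifert, Periodische Bewegungen mechanischer Systeme, {\it Math. Z.} {\bf 51} (1948), 197--216.

\bibitem{Sz} A. Szulkin, An index theory and existence of multiple brake orbits for star-shaped Hamiltonian systems, {\it Math. Ann.} {\bf 283} (1989), 241--255.

\end{thebibliography}

\end{document}
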